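\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\newcommand{\fro}[1]{\lVert #1\rVert_{\mathrm F}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\surf}{surf}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{Maximum Surface Area with $2d$ Vertices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how to place $2d$ points in the unit ball of $\R^d$ so that their convex hull has the largest surface area.
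We show that the regular cross-polytope is the unique optimum once $d$ exceeds an absolute constant, with no assumption on symmetry or combinatorial type.
The proof also gives a dimension-free stability estimate: for small $\eps$, any points that achieve a $1-\eps$ fraction of the optimum are within total squared distance $O(\eps)$ of the vertices of a regular cross-polytope.
\end{abstract}

\section{Introduction}

In the maximum surface area problem, we are given a dimension $d$ and a number $n>d$, and we look for points $q_1,\ldots,q_n$ in the unit ball of $\R^d$ that maximize the surface area $\surf(P)$ of $P=\conv\{q_1,\ldots,q_n\}$.
This is one of the classical extremal problems for polytopes studied by L.~Fejes T\'oth~\cite{FT64,FT72}.
It has been solved exactly in only a few cases.
\begin{enumerate}
\item For $d=2$, the regular $n$-gon is optimal.
\item For $d=3$ and $n=4,6,12$, the regular tetrahedron, octahedron and icosahedron are optimal. Fejes T\'oth proved this under the ``foot condition'' that every facet contains the projection of the center onto its plane, and Linhart later removed the condition (see the account in~\cite{DHL21}). Donahue, Hoehner and Li~\cite{DHL21} solved the case $n=5$.
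\item For $n=d+1$, the regular simplex is optimal in every dimension, by a theorem of Tanner~\cite{Tan74}.
\end{enumerate}

For $d\ge5$, the only regular polytope with simplicial facets other than the simplex is the \emph{regular cross-polytope} $\conv\{\pm e_1,\ldots,\pm e_d\}$, where $e_1,\ldots,e_d$ is an orthonormal basis.
It has $2d$ vertices and surface area $2^d\sqrt d/(d-1)!$.
Is it optimal for $n=2d$?
The competitors need not be centrally symmetric, they need not satisfy the foot condition, and they can have exponentially more facets than the cross-polytope.

To state our answer, we use the following measure of how far a list of points is from a regular cross-polytope.

\begin{definition}[Distance to a Cross-Polytope]
For a list $Q=(q_1,\ldots,q_n)$ of points in $\R^m$ with $n\ge 2m$, let
\[
\delta(Q)^2:=\min\sum_{i=1}^m\big(|q_{a_i}-e_i|^2+|q_{b_i}+e_i|^2\big),
\]
where the minimum is over all orthonormal bases $e_1,\ldots,e_m$ of $\R^m$ and all choices of $2m$ distinct indices $a_1,b_1,\ldots,a_m,b_m$.
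\end{definition}

\subsection{Main Result}

We answer the question affirmatively in all sufficiently high dimensions.

\begin{theorem}\label{t:main}
There are absolute constants $d_0$ and $c>0$ such that the following holds for every $d\ge d_0$.
If $Q$ is a list of $2d$ points in the unit ball of $\R^d$, then
\[
\surf(\conv Q)\le\frac{2^d\sqrt d}{(d-1)!}\cdot\exp\big(-c\min\{\delta(Q)^2,1\}\big).
\]
In particular, among all polytopes in the unit ball with at most $2d$ vertices, the inscribed regular cross-polytopes are the only ones of maximum surface area.
\end{theorem}

As far as we know, this is the first determination of the maximum in high dimensions for any number of vertices other than $d+1$.
Note that $\delta(Q)^2$ is a sum over all $2d$ points and not an average.
Thus even one point that is misplaced by a constant distance costs a constant fraction of the surface area.
The dependence on $\delta(Q)$ has the right order near zero: rotating the pair $\pm e_1$ by a small angle $\alpha$ in the plane of $e_1$ and $e_2$ gives $\delta(Q)=\Theta(\alpha)$ and multiplies the surface area by $1-O(\alpha^2)$.

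\begin{remark}
The threshold $d_0$ given by the proof is very large, and we have not tried to optimize it.
We do not settle the dimensions $4\le d<d_0$.
For those, \eqref{eq:proj-upper} and \eqref{eq:proj-mean} below show that the cross-polytope is optimal within a factor $\sqrt{\pi/2}\,e^{2/\pi}<2.4$.
\end{remark}

The proof studies a random facet of the polytope.
Section~\ref{s:framework} introduces this random facet, states the intermediate results, and deduces Theorem~\ref{t:main} from them.
Sections~\ref{s:volume} and~\ref{s:area} prove the intermediate results, and Appendix~\ref{a:background} lists the standard facts that we use.

\subsection{Related Work}

Hoehner and Ledford~\cite{HL23} studied weighted cone-volume functionals of inscribed polytopes, a family that includes the surface area, and proved sharp inequalities for several classes of polytopes.
For the volume, Berman and Hanes~\cite{BH70} found the optimal polytopes in $\R^3$ with up to eight vertices.
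Horv\'ath and L\'angi~\cite{HL16} solved the volume problem for $d+2$ vertices in every dimension and obtained results for $d+3$ vertices.

A neighboring question, known as Zong's problem in its polar form, asks whether the regular cross-polytope contains the largest concentric ball among all inscribed polytopes with $2d$ vertices.
Ivanov~\cite{Iva26} recently proved that it does so within a factor $0.98$.

Our starting point is the expression of the solid angle of a simplicial cone as a Gaussian integral over an orthant.
This is a classical device, used for example by Rogers~\cite{Rog64} in the study of packings.
We also use the comparison of moments of polynomials due to Bourgain~\cite{Bou91} and to Carbery and Wright~\cite{CW01}.

\section{The Framework}\label{s:framework}

We define the random facet in Section~\ref{ss:facet} and state a stability theorem for the volume in Section~\ref{ss:technical}.
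Section~\ref{ss:plan} gives the three steps that lead from volume to surface area, and Section~\ref{ss:ideas} explains the ideas behind them.

Throughout, $f\lesssim g$ means $f\le Cg$ for an absolute constant $C$.
We write $|\cdot|$ for the Euclidean norm and $\fro{\cdot}$ for the Frobenius norm.
For a random vector $y$, let $\Var(y):=\E|y-\E y|^2$.
For a polytope $P\subset\R^m$, we use the normalizations
\[
Z(P):=m!\,\vol_m(P)\qquad\text{and}\qquad A(P):=(m-1)!\,\surf(P).
\]
The regular cross-polytope has $Z=2^m$ and $A=2^m\sqrt m$.
As usual, a polytope contained in a hyperplane has surface area equal to twice its $(m-1)$-dimensional volume, so that $A(\conv Q)$ is continuous in $Q$.

A list of more than $m$ points in $\R^m$ is \emph{generic} if every $m+1$ of them are affinely independent.
In that case each facet of the convex hull contains exactly $m$ of the points, and we identify the facet with the set $B$ of their indices.

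\subsection{The Random Facet}\label{ss:facet}

Let $v_1,\ldots,v_n\in\R^m$ be generic, and suppose that their convex hull $P$ contains the origin in its interior.
For a facet $B$, let $V_B$ be the matrix with columns $v_j$, $j\in B$.
Then $Z(P)=\sum_B|\det V_B|$.
The \emph{random facet} is the facet $B$ chosen with probability $|\det V_B|/Z(P)$.
Its distribution is unchanged when an invertible linear map is applied to the points.

Given $B$, let $t=(t_j)_{j\in B}$ consist of the absolute values of $m$ independent standard Gaussians.
Define
\[
p_j:=\Pr(j\in B),\qquad y:=\sum_{j\in B}v_j,\qquad w:=\sum_{j\in B}t_jv_j .
\]
We have $\sum_jp_j=m$.
Since $\E t_j=\sqrt{2/\pi}$ and $\E t_j^2=1$, conditioning on $B$ gives
\begin{equation}\label{eq:cov-w}
\E w=\sqrt{2/\pi}\,\E y\qquad\text{and}\qquad
\Cov(w)=\Big(1-\frac2\pi\Big)\sum_jp_jv_jv_j^\top+\frac2\pi\Cov(y).
\end{equation}
For the regular cross-polytope, $w$ is a standard Gaussian vector.
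In general, comparing $w$ with a Gaussian gives a formula for the volume.

\begin{lemma}\label{l:cone}
For every $b\in\R^m$,
\begin{equation}\label{eq:cone}
\E\exp\Big(\frac{|t|^2-|w-b|^2}{2}\Big)=\frac{2^m}{Z(P)}.
\end{equation}
Consequently,
\begin{equation}\label{eq:jensen}
\log\frac{2^m}{Z(P)}\ge\frac{m-\Var(w)}2 .
\end{equation}
\end{lemma}

\begin{proof}
The density of $t$ on $\R_+^m$ is $2^m(2\pi)^{-m/2}e^{-|t|^2/2}$.
So the left side of \eqref{eq:cone} equals
\[
\frac{2^m}{Z(P)}\sum_B(2\pi)^{-m/2}\,|\det V_B|\int_{\R_+^m}e^{-|V_Bt-b|^2/2}\,dt .
\]
The term indexed by $B$ is the measure of the cone $V_B\R_+^m$ under $N(b,I)$.
These cones cover $\R^m$ and have disjoint interiors, so the sum is $1$.
For \eqref{eq:jensen}, take $b=\E w$ and apply Jensen's inequality.
\end{proof}

\subsection{Main Technical Theorem}\label{ss:technical}

The following theorem bounds the volume and describes the lists that come within a constant factor of the bound.
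It allows two extra points, because we will also apply it to projections of $2d$ points onto hyperplanes of $\R^d$.

\begin{theorem}\label{t:volume}
There is an absolute constant $C_1\ge1$ with the following property.
Let $m\ge2$ and $s\in\{0,2\}$, let $Q$ be a generic list of $2m+s$ points in the unit ball of $\R^m$, and define the \emph{deficit}
\[
\eta:=\log\frac{2^m}{Z(\conv Q)}+\frac s\pi .
\]
Then $\eta\ge0$. Moreover, if $\eta\le3$, then $\delta(Q)^2\le C_1(\eta+s)$.
\end{theorem}

\subsection{The Proof Plan}\label{ss:plan}

In the next three propositions, $Q$ is a generic list of $2d$ points in the unit ball of $\R^d$, where $d\ge3$.
We write $P=\conv Q$, $A=A(P)$, $Z=Z(P)$, $\delta=\delta(Q)$ and $\eta=\log(2^d/Z)$.

\subsubsection{Bounded Distance}

A polytope with large surface area has a large projection.
Applying Theorem~\ref{t:volume} to that projection locates the points up to a bounded total error.

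\begin{proposition}\label{p:bounded}
There is an absolute constant $C_2$ such that $A\ge2^{d-1}\sqrt d$ implies $\delta\le C_2$.
\end{proposition}

\subsubsection{First-Order Comparison}

The cross-polytope satisfies $A=\sqrt d\,Z$.
The next statement bounds $A-\sqrt d\,Z$ by a term that is linear in $\delta$.

\begin{proposition}\label{p:first}
We have $A\le\sqrt d\,Z+6\cdot2^d\delta$.
\end{proposition}

\subsubsection{Second-Order Comparison}

Near the cross-polytope, the loss in volume may be only quadratic in $\delta$, so there we need an error term that is also quadratic.

\begin{proposition}\label{p:second}
If $\eta\le1$ and $\delta\le1/4$, then $A\le Z\big(d+\pi\eta+1800\sqrt d\,\delta^2\big)^{1/2}$.
\end{proposition}

\subsubsection{Proof of Theorem~\ref{t:main}}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Both sides of the inequality are continuous in $Q$, so we may assume that $Q$ is generic.
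Let $\rho:=A/(2^d\sqrt d)$ and $\eta_0:=1/(16C_1)$.
We show that $\rho\le\exp(-c\min\{\delta^2,1\})$ with $c:=\eta_0/2$ when $d$ is large enough.
This is clear if $\rho<1/2$, so assume $\rho\ge1/2$.
Then $\delta\le C_2$ by Proposition~\ref{p:bounded}.

Suppose first that $\eta\ge\eta_0$.
By Proposition~\ref{p:first}, for large $d$,
\[
\rho\le e^{-\eta_0}+\frac{6C_2}{\sqrt d}\le e^{-\eta_0/2}=e^{-c}.
\]

Suppose next that $\eta<\eta_0$.
Theorem~\ref{t:volume} with $s=0$ gives $\eta\ge0$ and $\delta^2\le C_1\eta\le1/16$.
So Proposition~\ref{p:second} applies, and for large $d$,
\[
\rho\le\exp\Big(-\eta+\frac{\pi\eta}{2d}+\frac{900\,C_1\eta}{\sqrt d}\Big)\le e^{-\eta/2}\le e^{-\delta^2/(2C_1)}\le e^{-c\delta^2}.
\]
In both cases the required size of $d$ depends only on $C_1$ and $C_2$.

Finally, a polytope with fewer than $2d$ vertices is the convex hull of a list of $2d$ points with repetitions, and $\delta(Q)=0$ exactly when $Q$ lists the vertices of an inscribed regular cross-polytope.
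This gives the uniqueness statement.
\end{proof}

\subsection{New Ideas}\label{ss:ideas}

The first difficulty is that the points come with no pairing, and we have to find one with a total error that does not grow with the dimension.
We read the pairing off the correlations of the random facet.
A small deficit has two consequences.
One is that the vertices of a typical facet are nearly orthogonal.
The other is that the correlation between the events $i\in B$ and $j\in B$ is nearly the inner product of the two points.
So two points that are far from orthogonal rarely share a facet, which makes their correlation close to $-1$, which in turn makes them nearly antipodal.

The second difficulty is that a facet close to the center can have large area while contributing almost no volume.
We handle all such facets together through Cauchy's projection formula.
The volume bound for projections shows that the facet normals, weighted by area, cannot concentrate along any direction.
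As a result, the errors in the positions of the vertices enter the comparison between $A$ and $\sqrt d\,Z$ with an extra factor $1/\sqrt d$.
The loss in volume has no such factor, so it dominates in high dimensions.

\section{The Analysis of the Volume}\label{s:volume}

In this section we prove Theorem~\ref{t:volume}.
Let $n=2m+s$ and $P=\conv Q$, and let $a$ be the centroid of the body $P$.
Let $B$ be the random facet of the points $q_j-a$, and let $p_j=\Pr(j\in B)$.
The pyramid with apex $a$ over a facet $B$ has centroid $a+\frac1{m+1}\sum_{j\in B}(q_j-a)$, and $B$ is chosen in proportion to the volume of this pyramid.
Hence $\sum_jp_j(q_j-a)=0$.
Put
\[
M:=\sum_jp_j(q_j-a)(q_j-a)^\top\succ0\qquad\text{and}\qquad v_j:=M^{-1/2}(q_j-a).
\]
The points $v_j$ have the same random facet, and they satisfy
\begin{equation}\label{eq:isotropic}
\sum_jp_jv_j=0\qquad\text{and}\qquad\sum_jp_jv_jv_j^\top=I .
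\end{equation}
Their convex hull has normalized volume $Z':=Z(P)/\sqrt{\det M}$.
We use $t,y,w$ as in Section~\ref{ss:facet} for the points $v_j$.
By \eqref{eq:isotropic} and \eqref{eq:cov-w}, $\E y=\E w=0$.

Let $W$ be the $m\times n$ matrix with columns $\sqrt{p_j}\,v_j$.
Then $WW^\top=I$, so $\Pi:=W^\top W$ is an orthogonal projection of rank $m$, with entries
\[
\Pi_{ij}=\sqrt{p_ip_j}\,\inner{v_i}{v_j}.
\]
Write $\Pi^\perp:=I-\Pi$.
Define a random vector $\xi\in\R^n$ by $\xi_j:=(\mathbf 1_{j\in B}-p_j)/\sqrt{p_j}$ if $p_j>0$, and $\xi_j:=0$ otherwise.
Let $\Sigma:=\E\,\xi\xi^\top$, and let $n_0$ be the number of indices with $p_j=0$.
By \eqref{eq:isotropic}, we have $y=W\xi$.

For a positive definite $m\times m$ matrix $K$, let
\[
\Phi(K):=\tr K-m-\log\det K .
\]
This is the sum of $\lambda-1-\log\lambda\ge0$ over the eigenvalues $\lambda$ of $K$.
If $\Phi(K)\le6$, then all eigenvalues lie in a fixed compact subinterval of $(0,\infty)$, on which $(\lambda-1)^2\lesssim\lambda-1-\log\lambda$.
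Therefore
\begin{equation}\label{eq:Phi}
\Phi(K)\le6\quad\Longrightarrow\quad\fro{K-I}^2\lesssim\Phi(K)\quad\text{and}\quad\|K^{-1}\|_{\rm op}\lesssim1 .
\end{equation}

\subsection{Decomposition of the Deficit}

Let $D\ge0$ be the gap in \eqref{eq:jensen} for the points $v_j$.
By \eqref{eq:cov-w} and \eqref{eq:isotropic},
\begin{equation}\label{eq:D}
D=\log\frac{2^m}{Z'}-\frac{m-\Var(w)}2=\log\frac{2^m}{Z'}-\frac{m-\E|y|^2}\pi .
\end{equation}

\begin{lemma}\label{l:deficit}
The deficit is the following sum of nonnegative terms:
\[
\eta=D+\frac1\pi\Big(n_0+\E|\Pi^\perp\xi|^2\Big)+\frac12\Big(\Phi(M)+m|a|^2+\sum_jp_j\big(1-|q_j|^2\big)\Big).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:D} and the definition of $Z'$,
\[
\eta=D+\frac{m+s-\E|y|^2}\pi-\frac12\log\det M .
\]
We have $|y|^2=|\Pi\xi|^2$ and $\E|\xi|^2=\sum_{j:\,p_j>0}(1-p_j)=n-n_0-m=m+s-n_0$.
Hence
\[
m+s-\E|y|^2=n_0+\E|\Pi^\perp\xi|^2 .
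\]
Since $\sum_jp_jq_j=ma$, we also have $\tr M=\sum_jp_j|q_j|^2-m|a|^2$.
Hence
\[
-\log\det M=\Phi(M)+m-\tr M=\Phi(M)+m|a|^2+\sum_jp_j\big(1-|q_j|^2\big).\qedhere
\]
\end{proof}

This proves that $\eta\ge0$.
For the rest of the section we assume $\eta\le3$, and we use that each term in Lemma~\ref{l:deficit} is at most $\eta$.

\subsection{Correlations of the Random Facet}

We first show that the covariance matrix of $\xi$ is close to the Gram matrix $\Pi$.

\begin{lemma}\label{l:correlation}
We have $\fro{\Sigma-\Pi}^2\lesssim\eta$.
\end{lemma}

\begin{proof}
Let $Y:=\E\,yy^\top=W\Sigma W^\top$ and $K:=\Cov(w)=(1-\frac2\pi)I+\frac2\pi Y$.
Apply \eqref{eq:jensen} to the points $K^{-1/2}v_j$.
Their normalized volume is $Z'/\sqrt{\det K}$, and $\Var(K^{-1/2}w)=m$.
So $\log(2^m/Z')\ge-\frac12\log\det K$.
By \eqref{eq:D}, this means that $\Phi(K)\le2D\le2\eta$.
Now \eqref{eq:Phi} gives $\fro{Y-I}^2\lesssim\eta$, and in particular $\|Y\|_{\rm op}\lesssim1$.

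We bound the blocks of $\Sigma-\Pi$ with respect to $\Pi$ and $\Pi^\perp$.
First,
\[
\fro{\Pi\Sigma\Pi-\Pi}^2=\fro{W^\top(Y-I)W}^2=\fro{Y-I}^2\lesssim\eta .
\]
Second, $\Pi^\perp\Sigma\Pi^\perp$ is positive semidefinite with trace $\E|\Pi^\perp\xi|^2\le\pi\eta$, so its squared Frobenius norm is at most $\pi^2\eta^2\lesssim\eta$.
Finally,
\[
\fro{\Pi\Sigma\Pi^\perp}^2\le\|\Pi\Sigma^{1/2}\|_{\rm op}^2\cdot\fro{\Sigma^{1/2}\Pi^\perp}^2=\|Y\|_{\rm op}\cdot\E|\Pi^\perp\xi|^2\lesssim\eta .\qedhere
\]
\end{proof}

The next lemma says that the change of coordinates moves the points very little, and that almost every point lies in the random facet with probability about one half.

\begin{lemma}\label{l:marginals}
We have
\[
\sum_jp_j|v_j-q_j|^2\lesssim\eta,\qquad\sum_j\Big(p_j-\frac12\Big)^2\lesssim\eta,\qquad\sum_j\Big(\Pi_{jj}-\frac12\Big)^2\lesssim\eta .
\]
\end{lemma}

\begin{proof}
Since $\Phi(M)\le2\eta$ and $|q_j-a|\le2$, \eqref{eq:Phi} gives $\fro{M-I}^2\lesssim\eta$ and $|v_j|\lesssim1$.
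We have $v_j-q_j=(I-M^{1/2})v_j-a$.
So, by \eqref{eq:isotropic},
\[
\sum_jp_j|v_j-q_j|^2=\fro{I-M^{1/2}}^2+m|a|^2\le\fro{I-M}^2+m|a|^2\lesssim\eta .
\]
Next, $\big||v_j|^2-1\big|\lesssim|v_j-q_j|+(1-|q_j|^2)$.
As $\Pi_{jj}=p_j|v_j|^2$, we obtain
\[
\sum_j(\Pi_{jj}-p_j)^2\lesssim\sum_jp_j|v_j-q_j|^2+\sum_jp_j\big(1-|q_j|^2\big)\lesssim\eta .
\]
On the other hand, $\Sigma_{jj}=1-p_j$ if $p_j>0$, and $\Pi_{jj}=0$ if $p_j=0$.
So Lemma~\ref{l:correlation} gives
\[
\sum_j\big(\Pi_{jj}-(1-p_j)\big)^2\le\fro{\Sigma-\Pi}^2+n_0\lesssim\eta .
\]
The difference of the vectors $(\Pi_{jj}-p_j)_j$ and $(\Pi_{jj}-1+p_j)_j$ is $(1-2p_j)_j$, and their sum is $(2\Pi_{jj}-1)_j$.
This proves the remaining two bounds.
\end{proof}

\subsection{Near-Orthogonality within a Facet}

For a facet $B$, define
\[
\theta_B:=\sum_{i,j\in B,\ i<j}\inner{v_i}{v_j}^2 .
\]

\begin{lemma}\label{l:facet}
There is a set $\mathcal G$ of facets such that $\Pr(B\in\mathcal G)\ge0.99$, and $\theta_B\lesssim\eta$ for every $B\in\mathcal G$.
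\end{lemma}

\begin{proof}
Let $X:=\frac12(|t|^2-|w|^2)$.
By \eqref{eq:cone} with $b=0$, we have $D=\log\E e^X-\E X$.
Put
\[
J_B:=\log\E[e^X\mid B]-\E[X\mid B]\ge0 .
\]
The logarithm is concave, so $\E J_B\le D\le\eta$.
Let $\mathcal G$ be the set of facets with $J_B\le100\eta$.
It has probability at least $0.99$ by Markov's inequality.

Fix $B\in\mathcal G$, and take expectations over $t$ only.
Let $U:=X-\E X$, which is a polynomial in $t$ of degree at most two with mean zero.
We have $e^u-1-u\ge\frac12u_+^2$ for all real $u$, where $u_+=\max\{u,0\}$.
The distribution of $t$ is log-concave, so Theorem~\ref{t:CW} gives
\[
e^{J_B}-1=\E[e^U-1-U]\ge\frac12(\E U_+)^2=\frac18(\E|U|)^2\gtrsim\E U^2 .
\]
Let $\bar t_j:=t_j-\E t_j$.
Then $U$ equals $-\sum_{i<j}\inner{v_i}{v_j}\bar t_i\bar t_j$ plus a sum of functions of single coordinates.
The products $\bar t_i\bar t_j$ with $i<j$ are orthogonal in $L^2$ to one another and to all such functions.
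Hence $\E U^2\ge(1-\frac2\pi)^2\theta_B$.
Since $J_B\le100\eta\le300$, we conclude that $\theta_B\lesssim e^{J_B}-1\lesssim\eta$.
\end{proof}

\subsection{Finding the Antipodal Pairs}

Given disjoint pairs of indices, their \emph{pair projection} is the $n\times n$ matrix that has the block
$\frac12\big(\begin{smallmatrix}1&-1\\-1&1\end{smallmatrix}\big)$
on each pair and is zero elsewhere.

\begin{lemma}\label{l:pairs}
There is a partition of $\{1,\ldots,n\}$ into pairs whose pair projection $\widehat\Pi$ satisfies $\fro{\Pi-\widehat\Pi}^2\lesssim\eta$.
\end{lemma}

\begin{proof}
Since $\Pi$ is an orthogonal projection, every index $i$ satisfies
\begin{equation}\label{eq:row}
\sum_{j\ne i}\Pi_{ij}^2=\Pi_{ii}-\Pi_{ii}^2=\frac14-\Big(\Pi_{ii}-\frac12\Big)^2 .
\end{equation}
Call two distinct indices $i,j$ \emph{partners} if $\Pi_{ij}\le-0.4$.
By \eqref{eq:row}, each index has at most one partner.
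We claim that
\begin{equation}\label{eq:nonpartners}
\sum_{i\ne j\text{ not partners}}\Pi_{ij}^2\lesssim\eta .
\end{equation}

Call an index $i$ \emph{typical} if $p_i\ge0.49$ and row $i$ of $\Sigma-\Pi$ has norm at most $0.01$.
By Lemmas~\ref{l:correlation} and~\ref{l:marginals}, the number of atypical indices is $O(\eta)$.
By \eqref{eq:row}, the terms of \eqref{eq:nonpartners} that involve an atypical index contribute $O(\eta)$.

Now let $i\ne j$ be typical indices that are not partners.
Then $\Sigma_{ij}\ge-0.41$, and so
\[
\Pr(i,j\in B)=\sqrt{p_ip_j}\,\big(\sqrt{p_ip_j}+\Sigma_{ij}\big)\ge0.49\cdot0.08>0.03 .
\]
With $\mathcal G$ from Lemma~\ref{l:facet}, it follows that $\Pr(i,j\in B\text{ and }B\in\mathcal G)\ge0.02$.
We also have $\Pi_{ij}^2\le\inner{v_i}{v_j}^2$.
Summing over all such pairs $i<j$,
\[
\sum\Pi_{ij}^2\le50\cdot\E\big[\theta_B\mathbf 1_{B\in\mathcal G}\big]\lesssim\eta .
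\]
This proves \eqref{eq:nonpartners}.

Let $\beta_i:=-\Pi_{ij}$ if $i$ has a partner $j$, and let $\beta_i:=0$ otherwise.
Then $0\le\beta_i\le\frac12$.
By \eqref{eq:row}, \eqref{eq:nonpartners} and Lemma~\ref{l:marginals},
\begin{equation}\label{eq:beta}
\sum_i\Big(\frac12-\beta_i\Big)^2\le\sum_i\Big(\frac14-\beta_i^2\Big)\lesssim\eta .
\end{equation}
In particular, only $O(\eta)$ indices have no partner.
Since $n$ is even, we can pair these indices arbitrarily, and we pair every other index with its partner.

Consider the contributions to $\fro{\Pi-\widehat\Pi}^2$.
The diagonal entries contribute $O(\eta)$ by Lemma~\ref{l:marginals}, and the entries between partners contribute $O(\eta)$ by \eqref{eq:beta}.
Each of the $O(\eta)$ arbitrary pairs contributes $O(1)$.
All other entries contribute $O(\eta)$ by \eqref{eq:nonpartners}.
\end{proof}

\subsection{Proof of Theorem~\ref{t:volume}}

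We have already shown that $\eta\ge0$.
Assume $\eta\le3$, and discard $s/2$ of the pairs from Lemma~\ref{l:pairs}.
This leaves $m$ pairs $\{a_i,b_i\}$, whose pair projection $\Pi_*$ satisfies $\fro{\Pi-\Pi_*}^2\lesssim\eta+s$.
Let $W_*$ be the $m\times n$ matrix whose $i$-th row has the entry $1/\sqrt2$ in column $a_i$, the entry $-1/\sqrt2$ in column $b_i$, and zeros elsewhere.
Then $W_*W_*^\top=I$ and $W_*^\top W_*=\Pi_*$.

The singular values $c_1,\ldots,c_m$ of $WW_*^\top$ lie in $[0,1]$.
By the singular value decomposition, there is an orthogonal matrix $R$ with $\tr(R^\top WW_*^\top)=\sum_ic_i$.
Then
\[
\fro{W-RW_*}^2=2m-2\sum_ic_i\le2m-2\sum_ic_i^2=\fro{\Pi-\Pi_*}^2\lesssim\eta+s .
\]
View $Q$ as the matrix with columns $q_j$.
By Lemma~\ref{l:marginals} and the inequality $|\sqrt{2p}-1|\le|2p-1|$,
\[
\fro{\sqrt2\,W-Q}^2\le4\sum_jp_j|v_j-q_j|^2+2\sum_j\big(\sqrt{2p_j}-1\big)^2\lesssim\eta .
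\]
Columns $a_i$ and $b_i$ of $\sqrt2\,RW_*$ are the $i$-th column of $R$ and its negative.
Therefore
\[
\delta(Q)^2\le\fro{Q-\sqrt2\,RW_*}^2\lesssim\eta+s,
\]
which completes the proof. \qed

\section{The Analysis of the Surface Area}\label{s:area}

We return to the notation of Section~\ref{ss:plan} and prove the three propositions stated there.
For a facet $B$ of $P$, let $\nu_B$ be its outer unit normal, let $r_B:=\max_{z\in P}\inner{z}{\nu_B}$, and let $\omega_B$ be $(d-1)!$ times its $(d-1)$-dimensional volume.
The number $r_B$ can be negative if $0\notin P$.
For a unit vector $u$, let $P_u$ be the orthogonal projection of $P$ onto $u^\perp$, viewed as a polytope in dimension $d-1$.
By Lemma~\ref{l:standard},
\begin{equation}\label{eq:standard}
\sum_B\omega_B=A,\qquad\sum_B\omega_Br_B=Z,\qquad\sum_B\omega_B\nu_B=0,\qquad\sum_B\omega_B|\inner{\nu_B}{u}|=2Z(P_u).
\end{equation}

\subsection{Projections}

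For almost every $u$, the projections of the points of $Q$ form a generic list of $2(d-1)+2$ points in the unit ball of $u^\perp$.
So Theorem~\ref{t:volume} with $m=d-1$ and $s=2$ gives
\begin{equation}\label{eq:proj-upper}
Z(P_u)\le2^{d-1}e^{2/\pi}\le2^d ,
\end{equation}
and by continuity this holds for every $u$.
The next lemma is the form in which we use this bound.

\begin{lemma}\label{l:normals}
For every real matrix $T$ with $d$ columns, $\sum_B\omega_B|T\nu_B|\le3\cdot2^d\,\fro T$.
\end{lemma}

\begin{proof}
By \eqref{eq:standard} and \eqref{eq:proj-upper}, $\sum_B\omega_B|\inner{\nu_B}{z}|\le2^{d+1}|z|$ for all $z\in\R^d$.
If $g$ is a standard Gaussian vector, then $|T\nu_B|=\sqrt{\pi/2}\;\E|\inner{\nu_B}{T^\top g}|$.
Hence
\[
\sum_B\omega_B|T\nu_B|\le\sqrt{\pi/2}\cdot2^{d+1}\,\E|T^\top g|\le\sqrt{2\pi}\cdot2^d\,\fro T .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:bounded}]
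Let $u$ be uniform on the unit sphere and let $g$ be a standard Gaussian vector in $\R^d$.
For every unit vector $\nu$, we have $\E|\inner{\nu}{u}|=\sqrt{2/\pi}\,/\,\E|g|\ge\sqrt{2/(\pi d)}$.
So \eqref{eq:standard} gives
\begin{equation}\label{eq:proj-mean}
A\le\sqrt{2\pi d}\cdot\E Z(P_u).
\end{equation}
Suppose that $A\ge2^{d-1}\sqrt d$.
The random variable $Z(P_u)/2^{d-1}$ then has mean at least $1/3$, and it is at most $2$ by \eqref{eq:proj-upper}.
So it is at least $1/6$ with probability at least $1/12$.
The random variable $\sum_j\inner{q_j}{u}^2$ has mean at most $2$, so it exceeds $25$ with probability at most $2/25<1/12$.
Thus we can fix a vector $u$ for which the projected list is generic,
\[
Z(P_u)\ge2^{d-1}/6,\qquad\text{and}\qquad\sum_j\inner{q_j}{u}^2\le25 .
\]

The projected list has deficit at most $\log6+2/\pi<3$.
By Theorem~\ref{t:volume}, some $2d-2$ of its points are within total squared distance $5C_1$ of $\pm e_1,\ldots,\pm e_{d-1}$, for an orthonormal basis $e_1,\ldots,e_{d-1}$ of $u^\perp$.
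Restoring the components along $u$ adds at most $25$.
Matching the two remaining points of $Q$ with $\pm u$ adds at most $8$.
Hence $\delta^2\le5C_1+33$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:first}}

After an orthogonal change of coordinates and a relabeling, the points of $Q$ are
\[
q_{i,+}=e_i+f_{i,+}\qquad\text{and}\qquad q_{i,-}=-e_i+f_{i,-}\qquad(1\le i\le d),
\]
where $e_1,\ldots,e_d$ is the standard basis and the $2d\times d$ matrix $F$ with rows $f_{i,\pm}^\top$ has $\fro F=\delta$.
We keep this notation for the rest of the section.
We claim that every facet satisfies
\begin{equation}\label{eq:pointwise}
1\le\sqrt d\,r_B+2|F\nu_B| .
\end{equation}

Write $\nu=\nu_B$ and $r=r_B$, and let $\zeta_i:=\max_\pm|\inner{f_{i,\pm}}{\nu}|$, so that $|\zeta|\le|F\nu|$.
The inequalities $\inner{q_{i,\pm}}{\nu}\le r$ give $|\nu_i|\le r+\zeta_i$ for all $i$.
If $r\ge0$, then $1=|\nu|\le\sqrt d\,r+|\zeta|$.
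If $r<0$, then $|\nu_i|\le\zeta_i$ and $|r|\le\zeta_i$ for all $i$.
In that case $1\le|\zeta|$ and $0\le\sqrt d\,r+|\zeta|$, and we add these two inequalities.
This proves \eqref{eq:pointwise}.

Multiply \eqref{eq:pointwise} by $\omega_B$ and sum over the facets.
By \eqref{eq:standard} and Lemma~\ref{l:normals}, we get $A\le\sqrt d\,Z+6\cdot2^d\delta$. \qed

\subsection{Proof of Proposition~\ref{p:second}}

Assume $\eta\le1$ and $\delta\le1/4$.
By \eqref{eq:pointwise}, every facet has $r_B\ge1/(2\sqrt d)$, so the origin is in the interior of $P$.
Let $B$ be the random facet of the points of $Q$ themselves, without any change of coordinates.
It is chosen with probability $\omega_Br_B/Z$.
Let $y$ be the sum of its vertices, and let $x:=\nu_B/r_B$.
By \eqref{eq:standard},
\begin{equation}\label{eq:x}
\E|x|=A/Z,\qquad\E x=0,\qquad\inner xy=d,\qquad|x|\le2\sqrt d .
\end{equation}
For any matrix $T$ with $d$ columns, Lemma~\ref{l:normals} gives $\E|Tx|\le3e^\eta\fro T\le9\fro T$.
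Since $|Tx|\le2\sqrt d\,\fro T$ always holds, we obtain
\begin{equation}\label{eq:second-moment}
\E|Tx|^2\le18\sqrt d\,\fro T^2 .
\end{equation}

For the regular cross-polytope, $x=y$ on every facet.
The next lemma is an approximate version of this identity.
It does not assume that $P$ has the combinatorial type of the cross-polytope.

\begin{lemma}\label{l:x-y}
We have $\Var(x-y)\le1800\sqrt d\,\delta^2$.
\end{lemma}

\begin{proof}
Let $\chi_{i,\pm}\in\{0,1\}$ indicate whether $q_{i,\pm}$ is a vertex of $B$, and put
\[
\sigma_i:=\chi_{i,+}-\chi_{i,-},\qquad\tau_i:=\chi_{i,+}+\chi_{i,-}-1,\qquad\zeta_i:=\max_\pm|\inner{f_{i,\pm}}{x}| .
\]
Then $|\zeta|\le|Fx|$, and $\sum_i\tau_i=0$ because $B$ has $d$ vertices.
We have $\pm x_i+\inner{f_{i,\pm}}{x}\le1$, with equality when $\chi_{i,\pm}=1$.

If $\tau_i=1$, adding the two equalities gives $\zeta_i\ge1$.
The vector $\tau$ has as many entries $-1$ as entries $1$, so
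\[
|\tau|^2\le2|\zeta|^2\le2|Fx|^2 .
\]
If $\tau_i=0$, then $\sigma_i=\pm1$ and $|x_i-\sigma_i|\le\zeta_i$.
If $\tau_i\ne0$, then $\sigma_i=0$ and $|x_i|\le1+\zeta_i$.
Hence
\[
|x-\sigma|^2\le2|\zeta|^2+2|\tau|^2\le6|Fx|^2 .
\]

Let $G$ and $H$ be the $d\times d$ matrices with columns $(f_{i,+}+f_{i,-})/2$ and $(f_{i,+}-f_{i,-})/2$, respectively.
Both have Frobenius norm at most $\delta\le1$.
Since $\chi_{i,\pm}=(1+\tau_i\pm\sigma_i)/2$, we have $y=\sigma+G(\mathbf 1+\tau)+H\sigma$, where $\mathbf 1$ is the all-ones vector.
Therefore
\[
x-y+G\mathbf 1=(I+H)(x-\sigma)-G\tau-Hx .
\]
The norm of this vector is at most $(2\sqrt6+\sqrt2)|Fx|+|Hx|\le7|Fx|+|Hx|$.
The vector $G\mathbf 1$ does not depend on $B$.
So, by \eqref{eq:second-moment},
\[
\Var(x-y)\le\E|x-y+G\mathbf 1|^2\le98\,\E|Fx|^2+2\,\E|Hx|^2\le1800\sqrt d\,\delta^2 .\qedhere
\]
\end{proof}

It remains to bound $\Var(y)$ from below.
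The points of $Q$ lie in the unit ball, so \eqref{eq:cov-w} gives $\Var(w)\le(1-\frac2\pi)d+\frac2\pi\Var(y)$.
Substituting this in \eqref{eq:jensen} yields
\[
\Var(y)\ge d-\pi\eta .
\]
By \eqref{eq:x}, $\Var(x-y)=\E|x|^2-2d+\Var(y)$.
Together with Lemma~\ref{l:x-y}, this gives
\[
(A/Z)^2\le\E|x|^2=2d-\Var(y)+\Var(x-y)\le d+\pi\eta+1800\sqrt d\,\delta^2 ,
\]
which is Proposition~\ref{p:second}. \qed

\appendix

\section{Background}\label{a:background}

The following identities are classical. The last one is Cauchy's projection formula.

\begin{lemma}[see~\cite{Sch14}]\label{l:standard}
Let $P\subset\R^d$ be a $d$-dimensional polytope.
Suppose that its facets have $(d-1)$-dimensional volumes $\alpha_B$ and outer unit normals $\nu_B$, and lie in the hyperplanes $\{z:\inner{z}{\nu_B}=r_B\}$.
Then, for every unit vector $u$,
\[
\sum_B\alpha_Br_B=d\vol_d(P),\qquad\sum_B\alpha_B\nu_B=0,\qquad\sum_B\alpha_B|\inner{\nu_B}{u}|=2\vol_{d-1}(P_u),
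\]
where $P_u$ is the orthogonal projection of $P$ onto $u^\perp$.
\end{lemma}

Lemma~\ref{l:facet} uses the following dimension-free comparison of moments.

\begin{theorem}[\cite{Bou91,CW01}]\label{t:CW}
There is an absolute constant $C$ such that, for every $m$, every random vector $t\in\R^m$ with a log-concave density, and every real polynomial $U$ of degree at most two,
\[
\big(\E\,U(t)^2\big)^{1/2}\le C\,\E|U(t)| .
\]
\end{theorem}

\end{document}
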